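# Linear stability does not imply nonlinear stability for the 2D Euler and Vlasov–Poisson equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, strictly monotone shear flows in a periodic channel that are linearly stable but nonlinearly Lyapunov unstable. Perturbations of size $1/n$ in a Gevrey norm reach a fixed size in the energy norm by time $O(n)$. The flows can be taken arbitrarily close to Couette flow in $H^\alpha$, for any $\alpha<5/2$. The same proof gives a linearly stable, nonlinearly unstable homogeneous equilibrium of the Vlasov–Poisson system. The mechanism is a resonance between three embedded eigenvalues.

## 1. Introduction

Can a smooth steady 2D Euler flow be stable for the linearized equation and yet Lyapunov unstable in the energy norm? We show that it can, and we answer the same question for the Vlasov–Poisson system.

### Previous results

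*Instability from growing modes.* An exponentially growing mode implies nonlinear instability under general hypotheses. This is due to Guo–Strauss [GS] for Vlasov–Poisson, and to Grenier [Gr], Bardos–Guo–Strauss [BGS] and Lin [L] for Euler.

*Stability.* The known stability theorems assume more than linear stability. Arnold [A] requires a definite energy–Casimir functional. Ionescu–Jia [IJ] and Masmoudi–Zhao [MZ], following Bedrossian–Masmoudi [BM], prove stability of monotone shear flows under Gevrey perturbations when there are no eigenvalues at all, including embedded ones. The Penrose condition plays the same role in Mouhot–Villani [MV].

*Instability without growing modes.* This is known in norms that detect derivatives of the vorticity [Ko, DEJ, DM], and in $L^\infty$ for discontinuous steady vorticities [EFN]. Such instabilities are compatible with Lyapunov stability in the energy norm.

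*Embedded eigenvalues.* Ren–Zhang [RZ] described the linear dynamics near $\tanh y$, which has an embedded eigenvalue. Li–Ren–Wang–Zhang [LRWZ] showed that an embedded eigenvalue rules out a uniform $L^2\to L^2$ bound for the linearized vorticity, and that a multiple one causes growth linear in time. Both papers concern the linearized equation.

*Formal theory.* For Hamiltonian ODEs, Cherry [Ch] showed that a resonance between modes of opposite energy can destabilize a linearly stable equilibrium. Such "explosive" resonances have long been predicted in plasmas and layered fluids from truncated amplitude equations [CRS, CA, KM]. To my knowledge, the resulting instability has not been proved for a smooth equilibrium of either equation considered here.

### Results

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Fix any $r>1$. The Gevrey class $G^r$ consists of the functions for which
$$\|f\|_{r,L}=\sup_{m\ge0}\frac{\|\nabla^m f\|_{L^\infty}}{L^m\,m!^{\,r}}$$
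is finite for some $L$. The Euler equations in $\mathbb T\times[-1,1]$, with impermeable walls and zero flux, are
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=(y+\partial_y\psi,-\partial_x\psi),\qquad -\Delta\psi=\omega+1,\qquad \psi|_{y=\pm1}=0. \tag{1}$$
The linearization at a shear flow $(b(y),0)$ is
$$\partial_tw+b\,\partial_xw+b''\partial_x(-\Delta)^{-1}w=0. \tag{2}$$

**Theorem 1.** Let $\alpha<5/2$ and $0<\eta<1$. There is a profile $b\in G^r$ with $\frac12\le b'\le1$, $\operatorname{supp}b''\subset(-\eta,\eta)$ and $\|b-y\|_{H^\alpha}<\eta$, and there are constants $C,L,\kappa>0$, with the following properties.

**(a) Linear stability.** The generator of (2) in $L^2$ has purely imaginary spectrum, and
$$\sup_{t\in\mathbb R}\|w(t)\|_{L^2}\le C\|w(0)\|_{H^2}.$$
On the invariant class $w=b''h$, equation (2) conserves a positive definite quadratic form equivalent to $\int|b''|h^2$.

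**(b) Nonlinear instability.** For every large $n$ there are a smooth solution $\omega^n$ of (1), with velocity $u^n$, and a time $0<t_n\le Cn$ such that
$$\|\omega^n(0)+b'\|_{r,L}\le C/n,\qquad \|u^n_2(t_n)\|_{L^2}\ge\kappa .$$
The datum $\omega^n(0)$ is a rearrangement of $-b'$ and equals $-b'$ for $|y|\ge\eta$.

**(c) An unstable orbit.** There is a solution of (1) with bounded vorticity such that, for all sufficiently negative $t$,
$$\|\omega(t)+b'\|_{L^2}\le C/|t|,\qquad \|u_2(t)\|_{L^2}\ge\kappa/|t|.$$

We write $z$ for the velocity variable in the Vlasov–Poisson system on $\mathbb T\times\mathbb R$:
$$\partial_tf+z\,\partial_xf-\partial_x\phi\,\partial_zf=0,\qquad -\partial_x^2\phi=\int f\,dz-\frac1{2\pi}\iint f\,dz\,dx. \tag{3}$$

**Theorem 2.** There are a compactly supported equilibrium $0\le F(z)\in G^r$ of (3) and constants $C,L,\kappa>0$ with the following properties.

**(a)** Solutions of the linearized equation satisfy $\sup_t\|\langle z\rangle w(t)\|_{L^2}\le C\|\langle z\rangle w(0)\|_{H^2}$.

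**(b)** For every large $n$ there are a smooth solution $f^n$, whose datum is a rearrangement of $F$, and a time $0<t_n\le Cn$ such that $\|f^n(0)-F\|_{r,L}\le C/n$ and $\|\partial_x\phi^n(t_n)\|_{L^2}\ge\kappa$.

**(c)** There is a bounded weak solution with $\|f(t)-F\|_{L^2}\le C/|t|$ and $\|\partial_x\phi(t)\|_{L^2}\ge\kappa/|t|$ for all sufficiently negative $t$.

In both theorems, part (b) uses a stronger norm for the data and a weaker norm for the solution than part (a). The instability is therefore a nonlinear effect. Since Theorem 1(b) concerns $u_2$, the solutions move a fixed distance away from every shear flow.

For $r\le2$, the profile $b$ satisfies the regularity, monotonicity and support hypotheses of [IJ], but it has embedded eigenvalues. The examples are resonant and non-analytic by construction. We make no claim about generic or analytic profiles.

### Method

The starting point is the key idea of [RZ]. An embedded eigenvalue $c$ is treated as a simple real zero of a Wronskian. The derivative of the Wronskian and the functional $\int w\,\varphi/(b-c)$, where $\varphi$ is the neutral stream function, then isolate an undamped part of the solution.

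We apply this idea to the nonlinear problem. We design a profile whose Wronskians have three resonant simple zeros (§4), and we apply the corresponding functionals to the nonlinearity. This yields an approximate solution in powers of $1/t$, up to any prescribed order $N$ (§5), in the spirit of the asymptotic solutions of ODEs in [KF].

As in Grenier's scheme [Gr], $N$ must exceed the exponent in an error estimate. The difficulty is that the profile depends on $N$: to keep all harmonics up to order $N$ away from singular critical layers, $b''$ must be concentrated in thin layers. The main step is a relative entropy estimate whose exponent does not depend on the thickness of these layers (§6).

We also use the conserved quadratic forms of Barston [B] (see also [HMH]), Arnold's Casimir functionals [A], and the vorticity-defect scaling of [BCY].

## 2. A common formulation

Both equations take the form
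$$\partial_t\zeta+u\cdot\nabla\zeta=0,\qquad u=\nabla^\perp\big(\tfrac12z^2+\mathcal G\zeta\big),\qquad \nabla^\perp=(\partial_z,-\partial_x), \tag{4}$$
on $\mathbb T\times I$. Here $\mathcal G$ acts on the $k$-th Fourier mode in $x$ as an integral operator $\mathcal G_k$ with kernel $g_k(z,z')$.

**Case (V).** For (3), take $\zeta=f$, $I=\mathbb R$, $g_0=0$, and $g_k=k^{-2}$ for $k\ne0$. Set $\varepsilon=0$.

**Case (E).** For (1), take $0<\varepsilon\le\frac14$ and $I=[-1/\varepsilon,1/\varepsilon]$, and write
$$\omega(t,x,y)=-1+\varepsilon\zeta(\varepsilon t,x,y/\varepsilon).$$
Then $\psi=\varepsilon^2\mathcal G\zeta$, with $g_k(z,z')=G_k(\varepsilon z,\varepsilon z')$ and
$$G_k(y,y')=\frac{\sinh\big(k(1+\min(y,y'))\big)\,\sinh\big(k(1-\max(y,y'))\big)}{k\sinh 2k}.$$
For $k=0$ this is understood as a limit. Thus $\varphi=\mathcal G_kq$ solves $-\varphi''+\varepsilon^2k^2\varphi=\varepsilon q$ with Dirichlet conditions.

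In both cases it is classical that smooth compactly supported data give global smooth solutions. The kernels $g_k=g_{-k}$ are real and symmetric, and
$$(1+|k|)|g_k|\le2,\qquad |\partial_zg_k|\le\varepsilon. \tag{5}$$
For $k\neq 0$, the number $\gamma_k=g_k(0,0)$ equals $k^{-2}$ in case (V) and $\tanh k/(2k)$ in case (E). It is positive, independent of $\varepsilon$, and strictly decreasing in $|k|$.

Let $J=[-3,3]$ and define
$$\|f\|_{1,2}=\int_J\|f(\cdot,z)\|_{L^2(\mathbb T)}\,dz,\qquad \|f\|_{\infty,2}=\sup_{z\in J}\|f(\cdot,z)\|_{L^2(\mathbb T)}.$$
By (5), Plancherel's theorem and Minkowski's inequality, any $f$ supported in $\mathbb T\times J$ satisfies
$$\|\mathcal Gf\|_{\infty,2}+\|\nabla\mathcal Gf\|_{\infty,2}\le C\|f\|_{1,2}. \tag{6}$$

We use the standard facts that $G^r$ is closed under products, derivatives, composition and inversion of diffeomorphisms, and that linear ODEs with $G^r$ coefficients and sources have $G^r$ solutions [Km].

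### The equilibria

Set
$$(c_1,c_2,c_3,c_4)=(-1,0,1,\sqrt5),\qquad(\sigma_1,\sigma_2,\sigma_3,\sigma_4)=(1,-1,1,-1).$$
Fix $\rho\in G^r(\mathbb R)$ supported in $[-1,1]$, with $0\le\rho\le1$ and $\int\rho=1$. Given $0<\mu\le\frac18$, $0<\delta\le\frac1{64}$ and points $z_j$ with $|z_j-c_j|\le\frac1{16}$, let $F$ be the compactly supported function with
$$F'(z)=\frac\mu\delta\sum_{j=1}^4\sigma_j\,\rho\Big(\frac{z-z_j}\delta\Big).$$
Put $S_m=\bigcup_j[z_j-m\delta,z_j+m\delta]$ for $m=1,\dots,4$. Then
$$0\le F\le\mu,\qquad \operatorname{supp}F'\subset S_1,\qquad \|F'\|_{L^1}=4\mu,\qquad \|F'\|_{L^\infty}\le\mu/\delta .$$

The function $F$ is a steady solution of (4) with velocity $(U,0)$, where $U=z+\partial_z\mathcal GF$. We have $|U-z|\le4\mu\varepsilon$ and $U'=1-\varepsilon F\in[\frac12,1]$. In particular $|U-c_j|\le\frac14$ on the $j$-th component of $S_4$. Hence the cubic
$$p(c)=-(c+\tfrac12)(c-\tfrac12)(c-\tfrac32)$$
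satisfies
$$\sigma_j\,p(U)\ge\tfrac1{64}\quad\text{on the $j$-th component of }S_4. \tag{7}$$

**Constants.** The parameters are chosen in this order: first $\mu$, then an integer $N$, then $\delta,\varepsilon$ and the $z_j$, and last a time $T_0$. In §§2–6:

- $C$ denotes an absolute constant.
- $K$ may depend on $\mu$, but **not on $N,\delta,\varepsilon$**.
- $C_*$ and $O(\cdot)$ may depend on $\mu,N,\delta,\varepsilon$ and the $z_j$, but not on any time parameter.

## 3. Linear stability

The linearization of (4) at $F$ is
$$\partial_tw+\partial_x\mathcal Aw=0,\qquad \mathcal A=U-F'\mathcal G. \tag{8}$$
We write $\mathcal R=\mathcal A^*=U-\mathcal GF'$, so that $\mathcal AF'=F'\mathcal R$. In the next lemma, operators act on $L^2(\mathbb T\times J)$, with inner product $\langle\cdot,\cdot\rangle$.

**Lemma 3.** There is a symmetric operator $B$, commuting with $\partial_x$, such that $p(\mathcal A)=p(U)+F'B$. For smooth real $w$ supported in $\mathbb T\times J$,
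$$\langle Bw,\partial_x\mathcal Aw\rangle=\langle p(U)w,\partial_x\mathcal Gw\rangle, \tag{9}$$
$$\|Bw\|_{\infty,2}+\|\nabla Bw\|_{\infty,2}\le C_0\|w\|_{1,2}, \tag{10}$$
where $C_0$ is an absolute constant.

*Proof.* Let $B_0=0$ and $B_n=-\sum_{i+j=n-1}U^i\mathcal G\mathcal A^j$. Telescoping gives
$$F'B_n=\mathcal A^n-U^n,\qquad B_n\mathcal A-UB_n=U^n\mathcal G-\mathcal G\mathcal A^n .$$
Hence $B_n\mathcal A-\mathcal A^*B_n=U^n\mathcal G-\mathcal GU^n$.

Expanding $\mathcal A^j$ shows that $B_n$ is the sum of all words
$$(-1)^mU^{i_0}\mathcal G(U^{i_1}F')\mathcal G\cdots(U^{i_{m-1}}F')\mathcal G\,U^{i_m},\qquad m\ge1,\quad i_0+\dots+i_m=n-m .$$
This set of words is invariant under reversal, so $B_n$ is symmetric. For $n\le3$, each word obeys a bound of the form (10). This follows from (6), the bounds on $U$ and $U'$, and the inequality $\|F'f\|_{1,2}\le4\mu\|f\|_{\infty,2}$.

Write $p(c)=\sum p_nc^n$ and set $B=\sum p_nB_n$. The operators $B\mathcal A$ and $p(U)\mathcal G$ then have the same antisymmetric part. If $\mathcal S$ commutes with $\partial_x$, then $\langle w,\mathcal S\partial_xw\rangle$ depends only on the antisymmetric part of $\mathcal S$. This gives (9). ∎

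From now on we assume
$$\mu\le\mu_0:=\frac1{128(16C_0+1)}.$$
Let $\mathcal H=L^2(|F'|\,dx\,dz)$.

**Proposition 4.** The equation $\partial_th+\partial_x\mathcal Rh=0$ conserves a quadratic form equivalent to $\|h\|_{\mathcal H}^2$. Every solution of (8) satisfies
$$\|\langle z\rangle w(t)\|_{L^2}\le C_*\min\Big\{\|\langle z\rangle w(0)\|_{H^2},\ (1+|t|)\|\langle z\rangle w(0)\|_{L^2}\Big\}. \tag{11}$$

*Proof.* The operator $\mathcal R$ is bounded on $\mathcal H$, and the evolution on the $k$-th mode is $e^{-ikt\mathcal R_k}$. Every $F'\mathcal R^n$ is symmetric, so this evolution conserves
$$Q(h)=\langle F'p(\mathcal R)h,h\rangle=\int F'p(U)h^2+\langle BF'h,F'h\rangle .$$
By Cauchy–Schwarz, $\|F'h\|_{1,2}^2\le4\mu\|h\|_{\mathcal H}^2$. So (7) and (10) give
$$\tfrac1{128}\|h\|_{\mathcal H}^2\le Q(h)\le C\|h\|_{\mathcal H}^2 .$$
Thus $e^{-t\partial_x\mathcal R}$ is a bounded group on $\mathcal H$.

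For general data, let $w^0(t,x,z)=w(0,x-tU(z),z)$. The solution of (8) is $w=w^0-F'h$, where
$$\partial_th+\partial_x\mathcal Rh=-\partial_x\mathcal Gw^0,\qquad h(0)=0 .$$
By (5), the source is bounded in $\mathcal H$ by $C_*\|\langle z\rangle w(0)\|_{L^2}$. Duhamel's formula gives the second bound in (11).

For the first bound it suffices to prove
$$\|\partial_x\mathcal Gw^0(t)\|_{L^2(\mathbb T\times J)}\le C_*t^{-2}\|\langle z\rangle w(0)\|_{H^2}. \tag{12}$$
Let $k\ne0$, $q\in L^2(J)$ and $\varphi=\mathcal G_kq$. Then
$$\int q\,\mathcal G_kw_k^0\,dz=\int_Ie^{-iktU}w_k(0)\,\varphi\,dz .$$
In case (V), $\varphi$ is a constant of size at most $C\|q\|_{L^2}$. In case (E), $\varphi$ vanishes on $\partial I$, and $\|\varphi\|_{H^2}\le C_*\|q\|_{L^2}$ uniformly in $k$.

Integrate by parts twice, using $U'\ge\frac12$. The first boundary term vanishes. The remaining terms are bounded by $C_*(kt)^{-2}\|\langle z\rangle w_k(0)\|_{H^2}\|q\|_{L^2}$. Duality and summation in $k$ give (12). ∎

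## 4. Three resonant embedded eigenvalues

Let $(k_1,k_2,k_3)=(1,-2,1)$ and $\theta_j=k_j(x-c_jt)$. Thus
$$\theta_1=x+t,\qquad\theta_2=-2x,\qquad\theta_3=x-t,\qquad\theta_1+\theta_2+\theta_3=0 .$$
We shall choose the $z_j$ so that $c_j$ is an eigenvalue of $\mathcal R_{k_j}$ for $j=1,2,3$. In the limit $\delta,\varepsilon\to0$, the Wronskian will be
$$W^0_k(c)=1-\gamma_k\,\mu\sum_{j=1}^4\frac{\sigma_j}{z_j-c}.$$

**Lemma 5.** There are $\mu\in(0,\mu_0]$ and irrational numbers $z_j^0$, with $|z_j^0-c_j|<\frac1{16}$, such that the following hold when $z_j=z_j^0$.

1. For $k\in\mathbb Z\setminus\{0\}$ and $c\in\mathbb Q$, we have $W_k^0(c)=0$ if and only if $(k,c)=(\pm k_i,c_i)$ for some $i\le3$.
2. The map $(z_1,z_2,z_3)\mapsto(W^0_{k_i}(c_i))_{i\le3}$ has invertible differential.
3. For $i\le3$, the number $P_i^0=\mu\sum_j\sigma_j(z_j-c_i)^{-2}$ has the sign of $\sigma_i$.

*Proof.* Put $z_j=c_j+\mu\xi_j$, with $\xi_4=0$. The three equations $W^0_{k_i}(c_i)=0$ become
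$$\frac{\sigma_i}{\xi_i}+\mu\sum_{j\ne i}\frac{\sigma_j}{c_j-c_i+\mu\xi_j}=\frac1{\gamma_{k_i}} .$$
At $\mu=0$ they have the nondegenerate solution $\xi_i=\sigma_i\gamma_{k_i}$. The implicit function theorem gives a nondegenerate solution $\xi(\mu)$, analytic on an interval around $0$. This proves (2) for small $\mu>0$. Statement (3) also holds for small $\mu>0$, because $\mu P_i^0\to\sigma_i\gamma_{k_i}^{-2}$.

For $i\le3$ we have $W_k^0(c_i)=1-\gamma_k/\gamma_{k_i}$, which vanishes only for $k=\pm k_i$. Also, no $z_j(\mu)$ equals $c_i$ for small $\mu>0$.

Now let $c$ be any other rational number, and let $k\neq0$. The two functions
$$\prod_j(z_j(\mu)-c)\qquad\text{and}\qquad W_k^0(c)\prod_j(z_j(\mu)-c)$$
are analytic in $\mu$ and nonzero at $\mu=0$. Each therefore has at most countably many zeros. There are countably many pairs $(k,c)$, so we can choose a small $\mu>0$ that avoids all these zeros. ∎

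Fix this $\mu$. Given $N\ge1$, let
$$\Lambda_N=\{(k,l/k):\ k,l\in\mathbb Z,\ 0<|k|\le2N,\ |l|\le N\}.$$
Let $Z\subset J$ be a union of four small closed intervals, centred at the $z_j^0$, that contains none of the finitely many speeds $l/k$. Take $\delta$ and $|z_j-z_j^0|$ so small that $S_4\subset Z$.

For $(k,c)\in\Lambda_N$, write
$$(\mathcal R_k-c)h=Mh-\gamma_k\int F'h,\qquad Mh=(U-c)h-\int\big(g_k(\cdot,z')-\gamma_k\big)F'(z')h(z')\,dz' .$$
By (5), $M$ differs from multiplication by $z-c$ by an operator of norm at most $C\varepsilon$ on $C^1(Z)$, uniformly in $\delta$. So $M$ is invertible for small $\varepsilon$. Define
$$e_{k,c}=M^{-1}1,\qquad W_k(c)=1-\gamma_k\int F'e_{k,c}.$$
The determinant $W_k$ plays the role of the Wronskian in [RZ]. It has the following properties.

**(W1)** If $W_k(c)\ne0$, then $\mathcal R_k-c$ is invertible, by the formula for a rank-one perturbation.

**(W2)** If $W_k(c)=0$, then $(\mathcal R_k-c)e_{k,c}=0$, and $(\mathcal R_k-c)h=f$ is solvable whenever $\int F'e_{k,c}f=0$. Indeed, let $h=M^{-1}f$. Since $F'M$ is symmetric,
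$$\int F'h=\int F'(Me_{k,c})h=\int F'e_{k,c}f=0 ,$$
so $h$ is a solution.

**(W3)** If $f\in G^r$, every solution of $(\mathcal R_k-c)h=f$ lies in $G^r$. Indeed, $h=(f+\varphi)/(U-c)$ with $\varphi=\mathcal G_k(F'h)$. In case (V), $\varphi$ is constant. In case (E), it solves the linear ODE $-\varphi''+\varepsilon^2k^2\varphi=\varepsilon F'(f+\varphi)/(U-c)$.

For $j\le3$, let $j',j''$ denote the other two indices in $\{1,2,3\}$. Put $e_j=e_{k_j,c_j}$, which is real, and define
$$P_j=\int F'e_j^2\,dz,\qquad \Gamma=\int F'\Big(U'e_1e_2e_3-\sum_{j=1}^3e_{j'}e_{j''}\,\partial_z\mathcal G_{k_j}(F'e_j)\Big)dz .$$
Note that $\partial_cW_{k_j}(c_j)=-\gamma_{k_j}P_j$.

**Proposition 6.** There is a constant $K$ with the following property. For every $N$ there is $\delta_N>0$ such that, whenever $\delta,\varepsilon\le\delta_N$, the $z_j$ can be chosen so that:

1. the zeros of $W_k(c)$ in $\Lambda_N$ are exactly $(\pm k_j,c_j)$, $j=1,2,3$;
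2. $\|e_j\|_{C^1(S_4)}\le K$, $\ K^{-1}\le P_j/k_j\le K$, and $K^{-1}\le-\Gamma\le K$.

*Proof.* Keep $z_4=z_4^0$. For $(k,c)\in\Lambda_N$, the number $W_k(c)$ depends continuously on $(z_1,z_2,z_3)$. As $(\delta,\varepsilon)\to0$,
$$e_{k,c}\to(z-c)^{-1}\ \text{ in }C^1(Z),\qquad W_k(c)\to W_k^0(c),$$
uniformly for $z_j$ near $z_j^0$.

By Lemma 5(2) and the stability of the Brouwer degree, the system $W_{k_i}(c_i)=0$, $i\le3$, has a solution for all small $\delta,\varepsilon$, and the solution can be chosen so that $z_j\to z_j^0$. Since $\Lambda_N$ is finite, Lemma 5(1) gives the first claim.

In this limit, the bound on $\|e_j\|_{C^1(S_4)}$ depends only on the distances $|z_i^0-c_j|$. Moreover $P_j\to P_j^0$, which has the sign of $k_j$. Finally, use (5), the identity
$$\frac1{(z+1)z(z-1)}=\frac1{2(z+1)}-\frac1z+\frac1{2(z-1)},$$
and the equations $W^0_{k_i}(c_i)=0$. They give
$$\Gamma\to\mu\sum_{j=1}^4\frac{\sigma_j}{(z_j^0+1)z_j^0(z_j^0-1)}=\frac1{\gamma_1}-\frac1{\gamma_2}<0 .$$
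None of these limits depends on $N$, which proves the second claim. ∎

Thus $F'e_j$ is an eigenfunction of $\mathcal A_{k_j}$. Its eigenvalue $c_j$ is embedded in the continuous spectrum $U(I)$.

## 5. An approximate solution

Fix $N$ and a profile given by Proposition 6.

### The equation for the level curves

Let $\chi\in G^r$ equal $1$ on $S_3$ and be supported in the interior of $S_4$. If $h(x,s)$ is small in $C^1(\mathbb T\times S_4)$, then $s\mapsto s+\chi(s)h(x,s)$ is a diffeomorphism of $I$. Call its inverse $Y_h(x,\cdot)$, and put
$$\zeta_h=F(Y_h),\qquad H_h=\tfrac12z^2+\mathcal G\zeta_h,\qquad \mathcal N(h)(x,s)=H_h(x,s+h(x,s)).$$

Let $h$ also depend on time. For $s\in S_3$, differentiating $Y_h(t,x,s+h)=s$ gives
$$\big(\partial_tY_h+\nabla^\perp H_h\cdot\nabla Y_h\big)(t,x,s+h)=-\frac{\partial_th+\partial_x\mathcal N(h)}{1+\partial_sh}. \tag{13}$$
So we want to solve $\partial_th+\partial_x\mathcal N(h)=0$ to high order.

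For a test function $\varphi(z)$,
$$\int(\zeta_h-F)\varphi\,dz=-\int F'(s)\int_s^{s+h}\varphi(z)\,dz\,ds .$$
Hence $\zeta_h-F$ has the Taylor expansion $\sum_{n\ge1}\frac{(-1)^n}{n!}\partial_z^{n-1}(F'h^n)$. It follows that
$$\mathcal N(h)\sim H_0+\mathcal Rh+\mathcal Q(h,h)+\sum_{n\ge3}\mathcal N_n(h,\dots,h), \tag{14}$$
where
$$2\mathcal Q(f,g)=U'fg-f\,\partial_z\mathcal G(F'g)-g\,\partial_z\mathcal G(F'f)+\mathcal G\partial_z(F'fg).$$
Each multilinear map $\mathcal N_n$ is built from products, $\partial_z$, $\mathcal G$, and multiplication by $G^r$ functions of $z$.

We use (14) only in the following sense. If $h$ is a polynomial in a parameter $\lambda$, with smooth coefficients and no constant term, then $\mathcal N(h)$ is smooth in all variables for small $\lambda$. Its Taylor coefficients in $\lambda$ are obtained by substitution in (14).

### The linear problem and the resonant coupling

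Let $V_m$ be the space of real functions
$$\sum_{0<|k|\le2m,\ |l|\le m}f_{kl}(s)\,e^{i(kx-lt)},\qquad f_{kl}\in G^r(S_4).$$
*Parity* refers to the reflection $(t,x)\mapsto(-t,-x)$. Let $[f,g]$ denote the average over $(t,x)\in\mathbb T^2$ of $\int F'fg\,ds$.

The operator $\mathcal L=\partial_t+\partial_x\mathcal R$ reverses parity, and acts on the harmonic $(k,l)$ as $ik(\mathcal R_k-l/k)$. Proposition 6 and (W1)–(W3) give the following statement.

**(S)** Let $m\le N$, and let $f\in V_m$ be even or odd. If $[f,e_j\cos\theta_j]=[f,e_j\sin\theta_j]=0$ for $j=1,2,3$, then $f=\mathcal Lh$ for some $h\in V_m$ of the opposite parity.

Next, an integration by parts shows that $[2\mathcal Q(f,g),q]$ is the average of
$$\int F'\big(U'fgq-fq\,\partial_z\mathcal G(F'g)-gq\,\partial_z\mathcal G(F'f)-fg\,\partial_z\mathcal G(F'q)\big)\,dz .$$
This is symmetric in $f,g,q$.

Suppose each argument has the form $e_i\cos\theta_i$ or $e_i\sin\theta_i$. The phases are pairwise linearly independent, so the expression vanishes unless the three indices are distinct. Since $\sin\theta_{j'}\sin\theta_{j''}\cos\theta_j$ has average $-\frac14$,
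$$\big[2\mathcal Q(e_{j'}\sin\theta_{j'},\,e_{j''}\sin\theta_{j''}),\ e_j\cos\theta_j\big]=-\Gamma/4 . \tag{15}$$

### The expansion

For $t<0$, put $\lambda=-1/t$. Then $d\lambda/dt=\lambda^2$.

**Proposition 7.** There are $h_m\in V_m$, for $1\le m\le N$, such that $h=\sum_{m=1}^N\lambda^mh_m$ satisfies
$$\partial_th+\partial_x\mathcal N(h)=O(\lambda^{N+1})$$
uniformly on $\mathbb T\times S_4$ as $t\to-\infty$. The leading term is $h_1=\sum_{j=1}^3a_je_j\sin\theta_j$, with $0<a_j\le K$.

*Proof.* Any $h_1$ of this form satisfies $\mathcal Lh_1=0$. We must solve
$$\mathcal Lh_{m+1}=-\big(mh_m+\partial_xq_{m+1}\big),\qquad 1\le m\le N-1, \tag{16}$$
where $q_{m+1}$ is the coefficient of $\lambda^{m+1}$ in the nonlinear part of (14). We have $q_2=\mathcal Q(h_1,h_1)$. For $m\ge2$, the difference $q_{m+1}-2\mathcal Q(h_1,h_m)$ depends only on $h_1,\dots,h_{m-1}$.

We require $h_m$ to have parity $(-1)^m$. The right side of (16) then lies in $V_{m+1}$, because $\partial_x$ removes the harmonics with $k=0$, and it has parity $(-1)^m$. Let $\tau_m=\sin$ for odd $m$ and $\tau_m=\cos$ for even $m$. By (S), equation (16) has a solution of the required parity provided that
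$$[mh_m+\partial_xq_{m+1},\ e_j\tau_m(\theta_j)]=0,\qquad j=1,2,3. \tag{17}$$

*The case $m=1$.* Integrate by parts in $x$ and use (15). Condition (17) becomes
$$\tfrac12P_ja_j+\tfrac14k_j\Gamma a_{j'}a_{j''}=0. \tag{18}$$
Equivalently, $a_j=\nu_ja_{j'}a_{j''}$ with $\nu_j=-k_j\Gamma/(2P_j)$. By Proposition 6, $K^{-1}\le\nu_j\le K$. So $a_j=(\nu_{j'}\nu_{j''})^{-1/2}$ is a solution with the stated bound.

*The case $m\ge2$.* The previous step provides $h_m$. We may add to it the function
$$\sum_j\beta_ja_je_j\tau_m(\theta_j),\qquad\beta\in\mathbb R^3,$$
which lies in $\ker\mathcal L$ and has the right parity. By (15) and (18), this changes the left side of (17) by
$$\tfrac12P_ja_j\big(m\beta_j+(-1)^m(\beta_{j'}+\beta_{j''})\big).$$
The matrix in parentheses has eigenvalues $m+2,\ m-1,\ m-1$ for even $m$, and $m-2,\ m+1,\ m+1$ for odd $m$. It is therefore invertible for every $m\ge2$, and we can choose $\beta$ so that (17) holds.

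This completes the induction. The coefficients are periodic in $t$, so Taylor's theorem in $\lambda$ gives the uniform remainder bound. ∎

For this $h$, write
$$Y_a=Y_h,\qquad \zeta_a=\zeta_h,\qquad u_a=\nabla^\perp H_h,\qquad R=(\partial_t+u_a\cdot\nabla)Y_a .$$
If $T_0\ge1$ is large, then for $t\le-T_0$:
$$|R|\le C_*\lambda^{N+1}\quad\text{wherever }Y_a\in S_3; \tag{19}$$
$$Y_a=z-\lambda\chi h_1+O(\lambda^2)\ \text{ in }C^1,\qquad \|h_1\|_{C^1}\le K; \tag{20}$$
$$\zeta_a-F=-\lambda F'h_1+O(\lambda^2)\ \text{ in }C^1,\qquad\operatorname{supp}(\zeta_a-F)\subset\mathbb T\times S_2. \tag{21}$$
The function $h_1$ has only the modes $|k|\le2$, and $\|F'\|_{L^1}=4\mu$. Hence (5) and (21) give
$$\|u_a-(U,0)\|_{L^\infty}+\int\sup_x|\zeta_a-F|\,dz\le K\lambda+C_*\lambda^2. \tag{22}$$

## 6. The nonlinear estimate

**Proposition 8.** There is $N_0$, depending only on $\mu$, such that the following holds for $N\ge N_0$ and any profile given by Proposition 6. If $T_0$ is large enough, then for every $T>T_0$ the solution of (4) with $\zeta(-T)=\zeta_a(-T)$ satisfies
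$$\delta\,\|\zeta(t)-\zeta_a(t)\|_{L^2}^2\le\lambda^{2N-1},\qquad -T\le t\le-T_0 .$$
On this time interval, $\zeta-\zeta_a$ is supported in $\mathbb T\times S_3$.

*Proof.* Put
$$w=\zeta-\zeta_a,\qquad v=u-u_a=\nabla^\perp\mathcal Gw,\qquad X^2=\delta\|w\|_{L^2}^2 .$$
Let $N\ge5$. Assume that
$$X^2\le2\lambda^{2N-1} \tag{23}$$
on an interval $[-T,t_1]$ with $t_1\le-T_0$. We show that the constant $2$ can be replaced by $1$. Since $X(-T)=0$, the proposition then follows by continuity.

**Step 1: localization.** We have $\|v\|_{L^\infty}\le C_*\|w\|_{L^4}$. In case (E) this is elliptic regularity. In case (V) it holds because $\|v\|_{L^\infty}\le C\|w\|_{L^1}$ and the set $\{w\ne0\}$ has bounded measure. Since $|w|\le1$, assumption (23) gives
$$\|v\|_{L^\infty}\le C_*\|w\|_{L^2}^{1/2}\le C_*\lambda^2. \tag{24}$$

Let $Y$ solve $(\partial_t+u\cdot\nabla)Y=0$ with $Y(-T)=Y_a(-T)$. Then $\zeta=F(Y)$. Along a trajectory of $u$, the label $Y$ is constant, while
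$$(\partial_t+u\cdot\nabla)Y_a=R+v\cdot\nabla Y_a. \tag{25}$$
By (19) and (24), the right side is $O(\lambda^2)$ as long as $Y_a\in S_3$. The total variation of $Y_a$ over such times is therefore at most $C_*/T_0$. Choose $T_0$ so that this is at most $\delta/2$. There are two cases.

- If $Y\in S_2$, then $|Y_a-Y|\le\delta/2$ at all times.
- If $Y\notin S_2$, then $Y_a$ cannot cross the gap of width $\delta$ between $\partial S_2$ and $S_1$. So $F'$ vanishes between $Y$ and $Y_a$.

Hence $w$ is supported in $D(t)=\{Y\in S_2\}$. For large $T_0$ we also have $|Y_a-z|\le\delta/4$. At each point of $D(t)$, the three numbers $Y$, $Y_a$, $z$ then lie in the interior of the same component of $S_3$.

Since $|S_3|=24\delta$, Cauchy–Schwarz, (6) and (10) give
$$\|w\|_{1,2}\le5X,\qquad\|v\|_{\infty,2}+\|Bw\|_{\infty,2}+\|\nabla Bw\|_{\infty,2}\le CX. \tag{26}$$

**Step 2: a coercive functional.** Let $\Pi(z)$ be a primitive of $p(U(z))$. Define
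$$d=\int_{Y_a}^{Y}\big(\Pi(s)-\Pi(Y_a)\big)F'(s)\,ds,\qquad \mathcal E=\iint d\;dx\,dz+\tfrac12\langle Bw,w\rangle .$$
By Step 1, $d$ vanishes outside $D(t)$. On $D(t)$, use (7) and the inequality $|s-Y_a|\ge(\delta/\mu)|F(s)-F(Y_a)|$. Since $F$ is monotone on each component of $S_3$,
$$d\ge\frac{\delta}{64\mu}\int_{Y_a}^Y\big(F(s)-F(Y_a)\big)F'(s)\,ds=\frac{\delta\,w^2}{128\mu}.$$
By (10) and (26), $|\langle Bw,w\rangle|\le25C_0X^2$. Since $\mu\le\mu_0$, we conclude that
$$\mathcal E\ge X^2,\qquad\mathcal E(-T)=0. \tag{27}$$

**Step 3: cancellation of the leading terms.** The derivative of $d$ with respect to $Y_a$ is $-\Pi'(Y_a)w$. Incompressibility, (25) and $v_2=-\partial_x\mathcal Gw$ give
$$\frac d{dt}\iint d=\langle p(U)w,\partial_x\mathcal Gw\rangle-\iint w\,v\cdot\nabla\big(\Pi(Y_a)-\Pi(z)\big)-\iint w\,\Pi'(Y_a)R .$$

Put $\tilde u=u-(U,0)$. The equation for $w$ is
$$\partial_tw+\partial_x\mathcal Aw=-\operatorname{div}\big(w\tilde u+(\zeta_a-F)v\big)-F'(Y_a)R .$$
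Pair it with $Bw$ and add the previous identity. By (9), the two terms $\langle p(U)w,\partial_x\mathcal Gw\rangle$ cancel. This leaves
$$\begin{aligned}\mathcal E'={}&-\iint w\,v\cdot\nabla\big(\Pi(Y_a)-\Pi(z)\big)+\iint\big(w\tilde u+(\zeta_a-F)v\big)\cdot\nabla Bw\\&-\iint R\,\big(\Pi'(Y_a)w+F'(Y_a)Bw\big).\end{aligned}\tag{28}$$

**Step 4: bounds independent of the layer thickness.** We have $\chi=1$ near $D(t)$. So (20) gives
$$|\nabla(\Pi(Y_a)-\Pi(z))|\le K\lambda+C_*\lambda^2\quad\text{on }D(t).$$
By (26), the first integral in (28) is at most $(K\lambda+C_*\lambda^2)X^2$ in absolute value.

The second integral is bounded by
$$\Big(\|\tilde u\|_{L^\infty}\|w\|_{1,2}+\|v\|_{\infty,2}\int\sup_x|\zeta_a-F|\,dz\Big)\|\nabla Bw\|_{\infty,2}.$$
By (22), (24) and (26), this is also at most $(K\lambda+C_*\lambda^2)X^2$.

The third integrand is supported where $Y_a\in S_3$. By (19) and (26), its integral is bounded by $C_*\lambda^{N+1}X$. Altogether,
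$$\mathcal E'\le(K_1\lambda+C_*\lambda^2)X^2+C_*\lambda^{N+1}X, \tag{29}$$
where $K_1$ depends only on $\mu$.

**Step 5: conclusion.** Insert (23) into (29). For large $T_0$,
$$\mathcal E'\le\big(2K_1+C_*\lambda^{1/2}\big)\lambda^{2N}\le(2K_1+1)\lambda^{2N}.$$
Integrating from $-T$ and using (27), we obtain
$$X^2\le\frac{2K_1+1}{2N-1}\,\lambda^{2N-1}.$$
This is the required improvement of (23) when $N\ge N_0:=K_1+5$. None of the conditions imposed on $T_0$ involves $T$. ∎

## 7. Proofs of Theorems 1 and 2

Fix $\mu$ by Lemma 5 and an integer $N\ge N_0$. Fix $\delta\le\delta_N$. In case (E), let $\varepsilon\le\delta_N$ be small. Choose the $z_j$ by Proposition 6.

**The profile.** In case (V) the equilibrium is $F$. In case (E) it is $b(y)=\varepsilon U(y/\varepsilon)$. Then $b'=1-\varepsilon F(y/\varepsilon)\in[\frac12,1]$, and $b''$ is supported in $[-3\varepsilon,3\varepsilon]$. The function $b-y$ has mean zero, so scaling and interpolation give
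$$\|b-y\|_{H^\alpha}\le C\varepsilon^{5/2-\alpha}\|F\|_{H^2},\qquad 1\le\alpha<\tfrac52 .$$
With $\delta$ fixed, $\|F\|_{H^2}$ is bounded independently of $\varepsilon$. We fix $\varepsilon$ so small that the conditions involving $\eta$ hold. It now suffices to prove (a)–(c) in the variables of (4).

**Part (a).** The uniform bound and the conserved form are given by Proposition 4. By (11), the linear group grows at most linearly in both time directions. Its generator therefore has purely imaginary spectrum.

**Part (b).** Let $\zeta^n$ be the solution in Proposition 8 with $T=2\pi n$. Since the $h_m$ are $2\pi$-periodic in $t$,
$$\zeta^n(-T)=\Theta(1/T,\cdot),\qquad\text{where }\ \Theta(\lambda,\cdot)=\zeta_{\sum_m\lambda^mh_m(0,\cdot)} .$$
For small $\lambda$, the function $\Theta$ is of class $G^r$ jointly in $(\lambda,x,z)$. Moreover $\Theta(0,\cdot)=F$, and $\Theta-F$ is supported in $\mathbb T\times S_2$. The mean value theorem in $\lambda$ gives
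$$\|\zeta^n(-T)-F\|_{r,L}\le C_*/n,$$
with $L$ independent of $n$.

Each $h_m$ has zero mean in $x$. So the set $\{s_1<Y_a<s_2\}$ has area $2\pi(s_2-s_1)$, and the datum is a rearrangement of $F$.

By Proposition 8 and (21), uniformly in $n$,
$$\zeta^n(t)-F=-\lambda F'h_1+O(\lambda^2)\quad\text{in }L^2,\qquad -2\pi n\le t\le-T_0, \tag{30}$$
and the left side is supported in $\mathbb T\times S_3$.

On $S_4$ we have $\mathcal G_2(F'e_2)=Ue_2$, because $c_2=0$. The $|k|=2$ component of $\mathcal G(F'h_1)$ there is therefore $-a_2Ue_2\sin2x$, which is nonzero and independent of $t$. After enlarging $T_0$, we deduce from (6) and (30) that
$$\|\partial_x\mathcal G\zeta^n(t)\|_{L^2(\mathbb T\times J)}\ge\kappa_0/|t|,\qquad -2\pi n\le t\le-T_0, \tag{31}$$
with $\kappa_0>0$ independent of $n$.

Up to a fixed factor, $\partial_x\mathcal G\zeta$ is the vertical velocity in case (E) and the electric field in case (V). Take $t=-T_0$ in (31) and translate time by $2\pi n$. This proves (b).

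**Part (c).** For $t\le-T_0$, the $\zeta^n$ are uniformly bounded and supported in $\mathbb T\times J$. By (4), their time derivatives are bounded in $H^{-1}$. A subsequence therefore converges weakly in $L^2$, locally uniformly on $(-\infty,-T_0]$.

The operator $\nabla\mathcal G$ is compact on $L^2(\mathbb T\times J)$, so the limit is a bounded weak solution of (4). By weak lower semicontinuity it satisfies (30) for all $t\le-T_0$, and hence also (31). This proves (c). ∎

**Remark (the exponent $5/2$).** This mechanism cannot occur near Couette flow in $H^\alpha$ with $\alpha>5/2$. There $b''$ is small in $C^\beta$ for some $0<\beta\le\frac12$. The stream function $\varphi\in H^1_0$ of any eigenmode, embedded or not, would satisfy
$$\|\varphi'\|_{L^2}^2\le\Big|\int\frac{b''|\varphi|^2}{b-c}\,dy\Big|\le C\|b''\|_{C^\beta}\|\varphi'\|_{L^2}^2,$$
by the Plemelj–Privalov bound for Cauchy integrals. This forces $\varphi=0$, so such flows satisfy the spectral hypothesis of [IJ]. The same threshold governs the existence of travelling waves near Couette flow [LZ].
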